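# Proper Moufang sets with non-nilpotent root groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjecture that the root groups of a proper Moufang set are nilpotent. The free group of rank two is the little projective group of continuum many proper Moufang sets with free root groups. Every group is the Hua subgroup of a Moufang set with non-solvable root groups. In addition, the little projective group can be made simple, or the root groups can be made locally finite $p$-groups.

## 1. Introduction

Groups act on the left. A *Moufang set* is a set $X$ with $|X|\ge 3$, together with *root groups* $U_x\le \operatorname{Sym}(X)$ for $x\in X$, such that

- $U_x$ fixes $x$ and acts regularly on $X\setminus\{x\}$;
- $gU_xg^{-1}=U_{gx}$ for all $g$ in the *little projective group* $G^\dagger=\langle U_x: x\in X\rangle$.

The group $G^\dagger$ is 2-transitive. Its two-point stabilizer is the *Hua subgroup*, and the Moufang set is *proper* if this subgroup is non-trivial. Tits introduced Moufang sets as the Moufang buildings of rank one. The following is a basic conjecture in the programme to classify them. See De Medts, Segev and Tent [DST]; it is recorded as open in [G, §2].

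**Nilpotency conjecture.** *The root groups of a proper Moufang set are nilpotent.*

### Previous results

The conjecture holds for finite Moufang sets, by the classification of Hering–Kantor–Seitz [HKS] and Shult [Sh]. The previously known proper Moufang sets come from algebraic, classical or mixed groups, including the Suzuki and Ree types. Their root groups are nilpotent of class at most three; see [DS, BDS]. Grüninger [G] observed that the conjecture would force a uniform bound on the class. Segev [Se] proved that a proper Moufang set with abelian root groups is *special*. In a special Moufang set, $U_x$ is the only normal subgroup of $G^\dagger_x$ that is regular on $X\setminus\{x\}$ [DST].

Free constructions of sharply 2-transitive groups began with Rips–Segev–Tent [RST] and Tent–Ziegler [TZ]. There are now simple examples [AT], finitely presented examples [NS] and examples of bounded exponent [Am]. All of these are improper as Moufang sets. Tent's sharply 3-transitive groups [T1] have non-split point stabilizers, so they have no root groups.

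### New results

**Theorem A.** *The free group of rank two has a faithful 2-transitive action with infinite cyclic two-point stabilizers and trivial three-point stabilizers. This permutation group is the little projective group of $2^{\aleph_0}$ pairwise non-isomorphic proper Moufang sets, all with non-abelian free root groups.*

So the conjecture is false. Moreover, a proper Moufang set is not determined by its little projective group, even as a permutation group.

**Theorem B.** *Let $H$ be any group. For each of the following conditions there is a Moufang set that satisfies it, has Hua subgroup $H$, and has no regular normal subgroup in $G^\dagger$.*

*(a) The root groups are non-abelian free.*

*(b) The group $G^\dagger$ is simple. The root groups are torsion-free, have exactly two conjugacy classes, and contain a prescribed torsion-free group $V$.*

*(c) The root groups are perfect, locally finite $p$-groups, for a prescribed odd prime $p$. If $H$ is not a $p$-group, then $G^\dagger$ is simple.*

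In particular, the conjecture fails even if one assumes at the same time that $G^\dagger$ is simple, that $|H|=2$, and that the root groups are locally nilpotent. Taking $H=1$ in (c) gives a by-product.

**Corollary C.** *For each odd prime $p$ there is a sharply 2-transitive group that has no regular normal subgroup and whose point stabilizers are locally finite $p$-groups.*

This gives a negative answer to Mazurov's question on locally finite point stabilizers [K, 12.48(a)]; I know of no earlier answer. We do not settle the case of nilpotent point stabilizers [T2, Remark 4.6], nor the conjectures about special Moufang sets.

### Method

Our construction resembles the setting of Weiß's work [W] on Moufang foundations. There, Moufang polygons are glued in a triangle. The glueings must respect the action of the Hua groups, and they can be twisted around the triangle. Weiß uses this compatibility to rule out foundations.

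We use a similar condition to construct objects instead. In place of polygons we glue three graphs, of girths at least $12$, $4$ and $6$. Our compatibility condition is axiom (H2) below. Non-positive curvature makes the compatible glueings integrable. The resulting object satisfies (H2) again, so the step can be iterated. Twisting the glueings forces $H$ into the little projective group.

Theorem A has an independent elementary proof by partial actions, a technique used in [TZ, NS].

## 2. Moufang sets from retractions

**Lemma 1.** *Let $G\le\operatorname{Sym}(X)$ be 2-transitive, with $|X|\ge3$. Fix distinct points $\infty,0$ and put $B=G_\infty$ and $H=G_{\infty,0}$. Let $\pi:B\to H$ be a homomorphism with $\pi|_H=\mathrm{id}$, and put $U=\ker\pi$. Then the groups $U_{g\infty}=gUg^{-1}$ form a Moufang set. Its little projective group is the normal closure of $U$ in $G$, and $G=G^\dagger H$.*

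*Proof.* The groups $U_x$ are well defined and permuted by $G$, since $U\trianglelefteq B$. The group $B$ is transitive on $X\setminus\{\infty\}$ with stabilizer $H$, and $U$ is a complement to $H$. So $U$ is regular on that set. Finally $G=G^\dagger H$ because $G^\dagger$ is 2-transitive. ∎

We will also use that a non-trivial normal subgroup of a 2-transitive permutation group is transitive.

## 3. Proof of Theorem A

Let $F$ be free on $a,t$. A *partial action* is a set $Y$ with two partial injections $a,t$. Its *pair graph* $\Pi(Y)$ has as vertices the ordered pairs of distinct points. For $s\in\{a,t\}$ it has an $s$-edge from $(x,y)$ to $(sx,sy)$ whenever both images are defined. Cycles and components refer to the underlying undirected multigraph.

Start with $\{\infty,0\}$, where $t$ swaps the two points and $a$ is nowhere defined. Its pair graph is a cycle of length two, the *base cycle*. Call a finite extension *good* if $a$ has no periodic point and the base cycle is the only cycle of the pair graph.

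A *free move* defines an undefined value $s^{\pm1}x$ to be a new point. Every new vertex of the pair graph then has valency at most one, and every new edge meets a new vertex. So free moves preserve goodness and do not merge old components.

**Lemma 2.** *If $Y$ is good and $x\neq y$ lie in $Y$, then $(x,y)$ is connected to the base cycle in some good extension of $Y$.*

*Proof.* Assume it is not connected to it already. Since $a$ has no periodic point, free moves allow a high power of $a$ to carry any given pair to a pair of new points.

Do this to $(\infty,0)$, obtaining $(p,q)$. Then do it to $(x,y)$, and define $t$ on the two resulting points by free moves, obtaining $(x',y')$. Call the result $Y_1$. In $Y_1$, the map $t^{-1}$ is undefined at $p,q$, and $a$ is undefined at $x',y'$.

Let $m=|Y_1|$. By free moves define $a^jx'$ and $a^jy'$ for $1\le j\le m$, and call the result $Y_2$. Put $x''=a^mx'$ and $y''=a^my'$. Now define
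$$tx''=p,\qquad ty''=q .$$
This adds the following edges to $\Pi(Y_2)$, together with their mirror images under the exchange of coordinates:

1. the edges $(\xi,z)\to(t\xi,tz)$, where $\xi\in\{x'',y''\}$ and $z\in Y_1$ is in the old domain of $t$;
2. the edge $(x'',y'')\to(p,q)$.

The second edge connects $(x,y)$ to the base cycle. It remains to show that no cycle is created.

Consider an edge of the first kind. Let $r$ be maximal such that $a^{-r}z$ is defined. The points $a^{-j}z$ are distinct and lie in $Y_1$, so $r<m$. Hence for $0\le j\le r$ the point $a^{-j}\xi$ lies outside $Y_1$, and $t^{\pm1}$ are undefined there in $Y_2$. So the component of $(\xi,z)$ in $\Pi(Y_2)$ is the path formed by the pairs $a^{-j}(\xi,z)$, $0\le j\le r$.

The head of each new edge lies in $Y_1^2$, and its tail has a coordinate in $\{x'',y''\}$. So this path meets exactly one new edge, in exactly one endpoint. Thus the edges of the first kind and their mirror images merely attach pendant paths.

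Now let $L,L'$ be the components of $(x'',y'')$ and $(y'',x'')$ in $\Pi(Y_2)$. Neither contains the base cycle, so both are finite trees. If $L=L'$, the exchange of coordinates would be an automorphism of a finite tree that preserves the directions of edges and fixes no vertex. This is impossible. So the last two edges attach two different trees to the component of the base cycle, and they create no cycle. ∎

Alternate free moves with applications of Lemma 2, so that every undefined value and every pair is eventually treated. The union is a countably infinite $F$-set $X$ whose pair graph is connected and has only the base cycle.

That graph is the Schreier graph of $F$ on pairs. So $F$ is 2-transitive and $H=F_{\infty,0}=\langle t^2\rangle$. If $t^{2k}\neq1$ fixed a third point $z$, then $(\infty,z)$ would lie on a second cycle. Hence three-point stabilizers are trivial, and the action is faithful.

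The group $B=F_\infty$ is the fundamental group of the Schreier graph of $X$. A spanning tree containing the $t$-edge from $\infty$ to $0$ gives a free basis $\mathcal B$ of $B$ with $t^2\in\mathcal B$. This basis is infinite. Indeed, $B$ is a maximal subgroup of infinite index, whereas by M. Hall's theorem [Ha] every finitely generated subgroup of $F$ is an intersection of subgroups of finite index.

Since $[F,F]$ is transitive, $B$ maps onto $F^{\rm ab}=\mathbb Z^2$. Choose a finite set $\mathcal S\subset\mathcal B$ that contains $t^2$ and whose image generates $F^{\rm ab}$. Choose $c\in\mathcal B\setminus\mathcal S$, and $w\in\langle\mathcal S\rangle$ with $\kappa=cw^{-1}\in[F,F]$. Define $\pi:B\to H$ by
$$\pi(t^2)=t^2,\qquad \pi(\mathcal S\setminus\{t^2\})=1,\qquad \pi(c)=t^2\pi(w),$$
and arbitrarily on the rest of $\mathcal B$. This gives $2^{\aleph_0}$ retractions, with distinct kernels. Each defines a Moufang set by Lemma 1.

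Let $U$ be one of these kernels. It is free, and it is non-abelian because it contains $[B,B]$. Since $\pi(\kappa)=t^2$, we have $B=U\langle\kappa\rangle$, so $U$ maps onto $F^{\rm ab}$. By Lemma 1, $F/G^\dagger$ is cyclic. Therefore $G^\dagger=F$, and the Moufang set is proper.

An isomorphism between two of these Moufang sets normalizes $F$ in $\operatorname{Sym}(X)$. The centralizer of $F$ is trivial, so the normalizer embeds in the countable group $\operatorname{Aut}(F)$. Hence there are $2^{\aleph_0}$ isomorphism classes. ∎

## 4. The glueing step

### 4.1 Complexes of groups

We recall what we need from [BH, Chapter III.C]. Write $\operatorname{Ad}(g)(x)=gxg^{-1}$.

Let $K$ be a connected complex made from copies of one Euclidean triangle, with glueings that preserve the three vertex types. A *complex of groups* over $K$ consists of:

- a group $G_\sigma$ for each cell $\sigma$;
- a monomorphism $\psi_{\sigma\rho}:G_\rho\to G_\sigma$ for each proper face $\sigma$ of a cell $\rho$;
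- for each flag $v\subset\varepsilon\subset\Delta$, an element $g_{v,\varepsilon,\Delta}\in G_v$ with $\psi_{v\varepsilon}\psi_{\varepsilon\Delta}=\operatorname{Ad}(g_{v,\varepsilon,\Delta})\psi_{v\Delta}$.

In dimension two there is no further cocycle condition.

The *link* of a vertex $v$ is the following graph. Its vertex set is $\bigsqcup_{\varepsilon\ni v}G_v/\psi_{v\varepsilon}(G_\varepsilon)$ and its edge set is $\bigsqcup_{\Delta\ni v}G_v/\psi_{v\Delta}(G_\Delta)$. The edge $g\psi_{v\Delta}(G_\Delta)$ has endpoints $g\,g_{v,\varepsilon,\Delta}^{-1}\psi_{v\varepsilon}(G_\varepsilon)$, for the two sides $\varepsilon$ of $\Delta$ at $v$. Its length is the angle of $\Delta$ at $v$.

The *fundamental group* $\Gamma$ is generated by the groups $G_\sigma$ and by symbols $[\sigma,\rho]$, one for each proper face $\sigma$ of each cell $\rho$. The relations are
$$[\sigma,\rho]\,x\,[\sigma,\rho]^{-1}=\psi_{\sigma\rho}(x),\qquad [v,\varepsilon][\varepsilon,\Delta]=g_{v,\varepsilon,\Delta}[v,\Delta],$$
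together with $[\sigma,\rho]=1$ along a chosen spanning tree of the barycentric subdivision of $K$.

**Developability theorem** (Gersten–Stallings, Haefliger; [BH, III.C.4.17], with [BH, III.C.2.13, III.C.3.7, II.5.6]). *Suppose every cycle in every link has length at least $360^\circ$. Then each $G_\sigma$ embeds in $\Gamma$, and $\Gamma$ acts by type-preserving isometries on a complete CAT(0) complex $Z$ with quotient $K$. The cells over $\sigma$ are the cosets in $\Gamma/G_\sigma$. The edge $gG_\varepsilon$ has endpoints $g[v,\varepsilon]^{-1}G_v$. The link in $Z$ of the vertex $G_v$ is the graph described above.*

A subgroup of $\Gamma$ with a finite orbit on $Z$ has a non-empty convex fixed set [BH, II.2.8]. Since types are preserved, this fixed set is a connected subcomplex.

### 4.2 Hua systems

Fix a group $H$. From now on $t$ has order two, $N=H\times\langle t\rangle$, and $\mathrm{pr}:N\to H$ is the projection.

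A *Hua system* consists of a group $G\ge N$, a transitive $G$-set $X$ with distinct points $\infty$ and $0=t\infty$, and a rule $\lambda$, subject to axioms (H1)–(H3). The action need not be faithful.

**(H1)** The stabilizer of the set $\{\infty,0\}$ is $N$, and $H$ fixes both points.

**(H2)** To each subgroup $L\le G$ with a finite orbit on $X$, the rule assigns an $H$-conjugacy class $\lambda_L$ of homomorphisms $L\to H$. We require $\mathrm{pr}\in\lambda_N$. If $M$ has a finite orbit, $f\in\lambda_M$ and $gLg^{-1}\le M$, we require $f\circ\operatorname{Ad}(g)|_L\in\lambda_L$.

Put $B=G_\infty$. By (H2), the members of $\lambda_B$ restrict to inner automorphisms of $H$. So there is a unique $\pi\in\lambda_B$ with $\pi|_H=\mathrm{id}$. Put $U=\ker\pi$.

**(H3)** The group $U$ has no involutions and acts freely on $X\setminus\{\infty\}$.

### 4.3 Glueing data

Fix a Hua system. Choose a set $Y\ni0$ of representatives for the $B$-orbits on $X\setminus\{\infty\}$. For $z\in Y$ let $D_z$ and $S_z$ be the pointwise and setwise stabilizers of $\{\infty,z\}$. By (H3), $\pi$ is injective on $D_z$.

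Define $z'\in Y$ by the condition that $(z,\infty)$ lies in the $G$-orbit of $(\infty,z')$. Choose $Y_+\subseteq Y$ containing exactly one element $\bar z$ of each set $\{z,z'\}$. The sets $\{\infty,y\}$ with $y\in Y_+$ represent the $G$-orbits on unordered pairs.

For $y\in Y_+$, use (H2) to choose $f_y\in\lambda_{S_y}$ that agrees with $\pi$ on $D_y$. Take $f_0=\mathrm{pr}$. Define a homomorphism
$$\iota_y:S_y\to N,\qquad \iota_y(g)=\begin{cases}f_y(g)&\text{if } g\in D_y,\\ f_y(g)\,t&\text{otherwise.}\end{cases}$$
It is injective by (H3), and $\iota_0=\mathrm{id}_N$.

For $z\in Y_+$ put $k_z=n_z=1$. For $z\notin Y_+$ choose $k_z\in G$ with $k_z(\infty,z)=(\bar z,\infty)$, and then choose $n_z\in tH$ with
$$\iota_{\bar z}(k_zgk_z^{-1})=n_z\pi(g)n_z^{-1}\qquad(g\in D_z).\tag{1}$$
Such an $n_z$ exists by (H2), because $t$ is central in $N$. Equation (1) also holds for $z\in Y_+$. **If $z\notin Y_+$ and $D_z=1$, then $n_z\in tH$ is arbitrary.** This is the twist that we use in Section 5.

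Finally, form the multiple HNN extension
$$\widehat B=\langle B,\ b_z\ (z\in Y)\mid b_0=1,\ \ b_z^{-1}gb_z=\pi(g)\ \ (g\in D_z)\rangle .$$
It is the fundamental group of a graph of groups with two vertex groups $B,H$ and with edge groups $D_z$. Its Bass–Serre tree $T$ has vertex set $\widehat B/B\sqcup\widehat B/H$, and the edge $gD_z$ joins $gB$ to $gb_zH$.

Extend $\pi$ to $\widehat\pi:\widehat B\to H$ by $b_z\mapsto1$, and put $\widehat U=\ker\widehat\pi$. This group acts freely on the edges of $T$ and on $\widehat B/H$. It is transitive on $\widehat B/B$, with stabilizer $U$. By Bass–Serre theory,
$$\widehat U=U*\Phi\quad\text{for some free group }\Phi. \tag{2}$$

### 4.4 Integration

**Proposition 3.** *Let $\theta:\widehat B\to B^*$ and $\pi^*:B^*\to H$ be homomorphisms with $\pi^*\theta=\widehat\pi$. Assume that*

- *$\theta$ is injective on $B$;*
- *the graph $(\ker\theta)\backslash T$ has girth at least $12$;*
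- *$U^*=\ker\pi^*$ has no involutions.*

*Identify $B$ with $\theta(B)$ and write $b_z$ for $\theta(b_z)$. Then there is a Hua system $(G^*,X^*,\lambda^*)$ with point stabilizer $B^*$ and retraction $\pi^*$ such that:*

1. *$G\le G^*$ and $X\subseteq X^*$ equivariantly, with the same $N$, $\infty$ and $0$;*
2. *every ordered pair of distinct points of $X$ lies in the $G^*$-orbit of $(\infty,0)$;*
3. *$k_zb_z=b_{\bar z}\,n_z$ in $G^*$ for all $z\in Y$.*

*Proof.* **The complex.** Use triangles with vertices $P,E,C$ and angles $30^\circ,90^\circ,60^\circ$, respectively. The cells of $K$ and their groups are as follows.

| Cell | Group | Maps to the groups of its faces |
|---|---|---|
| vertices $P,E,C$ | $B^*,N,G$ | |
| one edge $PC$ | $B$ | inclusions |
| one edge $PE$ | $H$ | inclusions |
| an edge $e_y$ from $C$ to $E$, for each $y\in Y_+$ | $S_y$ | inclusion into $G$; $\iota_y$ into $N$ |
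| a triangle $\Delta_z$ with sides $PC,PE,e_{\bar z}$, for each $z\in Y$ | $D_z$ | inclusions into $B,B^*,G$; $\pi$ into $H,N$; $\operatorname{Ad}(k_z)$ into $S_{\bar z}$ |

Put
$$g_{P,PE,\Delta_z}=b_z^{-1},\qquad g_{C,e_{\bar z},\Delta_z}=k_z,\qquad g_{E,e_{\bar z},\Delta_z}=n_z,$$
and assign $1$ to the other three flags of $\Delta_z$. By (1) and the relations of $\widehat B$, this is a complex of groups.

**The links.** At $P$, the edge $gD_z$ joins $gB$ to $gb_zH$, for $g\in B^*$. So the link is a disjoint union of copies of $(\ker\theta)\backslash T$. It has girth at least $12$.

At $C$, the vertices of the link are the points of $X$ and the unordered pairs of points. The edge $gD_z$ joins $g\infty$ to $gk_z^{-1}\{\infty,\bar z\}=\{g\infty,gz\}$. So the link is the barycentric subdivision of the complete graph on $X$. It has girth at least $6$.

At $E$, there are two vertices $H,tH$ of type $PE$. Every other vertex is a coset of some $\iota_y(S_y)$. It lies on exactly two edges, one to $H$ and one to $tH$. If $y'=y$, this holds because $\pi(D_y)=\iota_y(S_y)\cap H$ has index two in $\iota_y(S_y)$. If $y'\ne y$, it holds because $S_y=D_y$, $n_y\in H$ and $n_{y'}\notin H$. So the link is complete bipartite and has girth at least $4$.

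The developability theorem therefore applies. Let $G^*=\Gamma$, and let $X^*=G^*/B^*$ be the set of vertices of $Z$ of type $P$.

**The relations.** Take the spanning tree consisting of $[P,PC]$, $[C,PC]$, $[P,PE]$, $[E,PE]$, all $[C,e_y]$ and all $[PC,\Delta_z]$. The six flag relations of $\Delta_z$ give
$$[P,\Delta_z]=[C,\Delta_z]=1,\qquad [PE,\Delta_z]=[E,\Delta_z]=b_z^{-1},$$
$$[e_{\bar z},\Delta_z]=k_z,\qquad [E,e_{\bar z}]\,k_z=n_zb_z^{-1}.$$
For $z=y\in Y_+$ the last relation reads $[E,e_y]=b_y^{-1}$. Substituting this back proves (3).

The relations identify the copies of $B$ in $G$ and in $B^*$. Since $b_0=1$ and $\iota_0=\mathrm{id}$, they also identify the vertex group $N$ with the subgroup $N$ of $G$. We write $P,E,C$ also for the base vertices of $Z$. Their stabilizers are $B^*,N,G$.

**Assertions (1) and (2).** The edges of type $PC$ at $C$ are indexed by $X$. Edges of $Z$ are geodesics and geodesics are unique, so these edges have distinct second endpoints. Hence $g\infty\mapsto gP$ embeds $X$ in $X^*$.

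The link at $C$ shows that any two points of $X$ have a common neighbour of type $E$. The vertex $E$ has exactly two neighbours of type $P$, namely $P$ and $tP$, and $t$ swaps them. Since $G^*$ is transitive on vertices of type $E$, assertion (2) follows.

**Axiom (H1).** The vertices $H$ and $tH$ are at distance $180^\circ$ in the link at $E$. So $E$ is the midpoint of the geodesic from $P$ to $tP$. An element preserving $\{P,tP\}$ therefore fixes $E$ and lies in $N$.

**Axiom (H2).** Let $L\le G^*$ have a finite orbit on $X^*$. Its fixed set $Z^L$ is a non-empty connected subcomplex. Each vertex of $Z^L$ gives a conjugacy class of homomorphisms $L\to H$, represented by
$$l\mapsto\pi^*(g^{-1}lg)\ \text{ at }gP,\qquad l\mapsto\mathrm{pr}(g^{-1}lg)\ \text{ at }gE,\qquad l\mapsto f(g^{-1}lg)\ \text{ at }gC,$$
where $f\in\lambda_{g^{-1}Lg}$.

The last formula requires $g^{-1}Lg$ to have a finite orbit on $X$. A subgroup of finite index in $g^{-1}Lg$ fixes $C$ and some vertex of type $P$. By connectedness it fixes an edge at $C$. It thus preserves a point or an unordered pair of $X$, as required.

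These classes do not depend on the coset representative $g$. They also agree at the two ends of each edge of $Z^L$. To see this, conjugate the edge to a base edge. There are three cases.

- For $PC$, we have $L\le B$, and $\pi^*|_B=\pi\in\lambda_B$.
- For $PE$, we have $L\le H$, and both $\pi^*$ and $\mathrm{pr}$ are the identity on $H$.
- For $e_y$, the endpoints are $C$ and $b_yE$, and $L\le S_y$. Here $\mathrm{pr}(b_y^{-1}lb_y)=\mathrm{pr}(\iota_y(l))=f_y(l)$, and $f_y\in\lambda_{S_y}$.

So all vertices of $Z^L$ give the same class, which we call $\lambda^*_L$. If $M$ has a finite orbit and $gLg^{-1}\le M$, compute $\lambda^*_M$ at a vertex $v$ fixed by $M$, and $\lambda^*_L$ at $g^{-1}v$. This gives the compatibility in (H2). The vertices $E$ and $P$ give $\mathrm{pr}\in\lambda^*_N$ and $\pi^*\in\lambda^*_{B^*}$.

**Axiom (H3).** Let $1\ne u\in U^*$. No $B^*$-conjugate of $u$ lies in $H$. So $u$ fixes no edge of type $PE$ at $P$.

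Suppose $u$ fixes an edge of type $PC$ at $P$. After conjugating in $B^*$, this is the base edge and $u\in U$. By (H3) for $G$, the element $u$ fixes no point of $X$ other than $\infty$. It also preserves no unordered pair: otherwise $u^2$ would fix two points, and $u$ would be an involution. So $u$ fixes no other edge at $C$.

Since $Z^u$ is connected, it consists of $P$ and some edges from $P$ to vertices of type $C$. Hence $P$ is the only fixed point of $u$ in $X^*$. ∎

## 5. Proof of Theorem B

### 5.1 Three ways to apply Proposition 3

**Case (a).** Take $B^*=\widehat B$ and $\theta=\mathrm{id}$. By (2), $U^*=U*\Phi$, and this group has no involutions.

**Case (b).** Assume $U$ is torsion-free. Following Higman–Neumann–Neumann [HNN], let $B^*$ be the multiple HNN extension of $\widehat B$ with a stable letter conjugating $u$ to $u'$ for each pair $u,u'\in U\setminus\{1\}$. Let $\theta$ be the inclusion, and let $\pi^*$ kill the new letters.

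An element of finite order in $U^*$ is conjugate into $\widehat B\cap U^*=U*\Phi$. So $U^*$ is torsion-free. All non-trivial elements of $U$ are conjugate in $U^*$.

**Case (c).** For a group $R$ put $R^{[0]}=R$ and $R^{[i+1]}=[R^{[i]},R^{[i]}](R^{[i]})^p$. Let $\mathcal P$ be the class of groups $R$ with $R^{[d]}=1$ for some $d$. Its members are locally finite $p$-groups of finite exponent. It is closed under extensions and Cartesian powers.

Assume $U^{[d]}=1$. By (2), $U$ is a retract of $\widehat U$, so $\widehat U^{[d]}\cap B=1$. Hence for $i\ge d$ the normal subgroup $\widehat U^{[i]}$ of $\widehat B$ acts freely on $T$. Let $T_i=\widehat U^{[i]}\backslash T$. This graph is bipartite, and $T_{i+1}$ is its mod $p$ homology cover.

Passing to this cover strictly increases a finite girth, by a standard argument. Suppose a cycle in $T_{i+1}$ had length equal to the girth of $T_i$. It would project to an embedded cycle, which is non-zero in $H_1(T_i;\mathbb F_p)$. But every closed path in $T_{i+1}$ projects to zero in that group.

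All these girths are even or infinite, so $T_{d+5}$ has girth at least $12$. Write
$$\widehat B/\widehat U^{[d+5]}=U'\rtimes H,\qquad\text{where } U\le U'\in\mathcal P .$$

We enlarge this group by a familiar wreath product device. Choose a power $q>1$ of $p$ with $u^q=1$ for all $u\in U'$. Let $A$ be the additive group of the group ring $(\mathbb Z/q)[H]$, with $H$ acting by left multiplication. Put
$$U^*=\operatorname{Map}(A,U')\rtimes A,\qquad\text{where } (cfc^{-1})(x)=f(x-c)\ \text{ for } c\in A.$$
Then $U^*\in\mathcal P$. The group $H$ acts on $U^*$ through its action on $A$ and by $(h\cdot f)(x)=hf(h^{-1}x)h^{-1}$. The constant functions embed $U'$ equivariantly in $U^*$. Take $B^*=U^*\rtimes H$, with the resulting map $\theta$ and the projection $\pi^*$. The hypotheses of Proposition 3 hold, since $p$ is odd.

Let $c\in A$ have order $q$, and let $u\in U'$. Define $f(r+ic)=u^i$, where $r$ runs over coset representatives of $\langle c\rangle$. Then $u=fcf^{-1}c^{-1}$.

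If $1\neq h\in H$, we may take $c=h-1\in A$. This is a commutator of $h$ with an element of $A$. Therefore
$$U\le[U^*,U^*],\quad\text{and $U$ lies in the normal closure in $B^*$ of each } h\in H\setminus\{1\}. \tag{3}$$

### 5.2 The initial system and the twist

Take symbols $v_{g,h}$ for $g,h\in H$, and let $H$ act on them by left multiplication on the first index. Define $U_0$ as follows.

- In case (a), it is the free group on these symbols.
- In case (b), it is the direct product of that free group with $V$, where $H$ acts trivially on $V$.
- In case (c), it is the elementary abelian $p$-group with these symbols as a basis.

Put $v_h=v_{1,h}$. In each case the elements $v_h^{\pm1}$ lie in pairwise distinct regular $H$-orbits. Set
$$B_0=U_0\rtimes H,\qquad G_0=B_0*_HN,\qquad X_0=G_0/B_0 .$$
Then $X_0$ is the vertex set of a tree with edges $g\{\infty,0\}$. The base edge has stabilizer $N$, and $U_0$ acts regularly on the neighbours of $\infty$. This gives (H1) and (H3). For (H2), use the restrictions of the retraction $G_0\to H$ that kills $U_0$ and $t$.

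Put $y_h=tv_ht\infty$ and $z_h=tv_h^{-1}t\infty$. For $1\ne v\in U_0$ we have $(\infty,tvt\infty)=t(0,v0)$, and the midpoint of $0$ and $v0$ in the tree is $\infty$. So an element carrying $(0,v0)$ to $(0,v'0)$ lies in $H$ and conjugates $v$ to $v'$.

It follows that the points $y_h,z_h$ $(h\in H)$ lie in pairwise distinct $B_0$-orbits and have trivial stabilizers in $B_0$. They are at distance two from $\infty$, so none is in the orbit of $0$. Also $tv_ht$ carries $(\infty,z_h)$ to $(y_h,\infty)$. In §4.3 we may therefore choose
$$y_h\in Y_+,\qquad z_h\in Y\setminus Y_+,\qquad k_{z_h}=tv_ht,\qquad n_{z_h}=th .$$

Apply Proposition 3 with these choices and with the group $B^*$ from the relevant case of §5.1. In the resulting group $G_1$,
$$tv_ht\,b_{z_h}=b_{y_h}\,th\qquad(h\in H),\tag{4}$$
where $v_h,b_{y_h},b_{z_h}\in U_1$. Moreover
$$v_1b_{z_1}\ne b_{y_1},\tag{5}$$
since otherwise two distinct edges of the link at $P$ would join $B_0$ to $b_{y_1}H$.

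### 5.3 The limit

Continue to apply Proposition 3, in the same case of §5.1 and with any glueing data. This gives an increasing sequence of Hua systems $(G_n,X_n)$, with point stabilizers $B_n$ and compatible retractions $\pi_n$ with kernels $U_n$. From now on let $G,X,B,\pi,U$ denote the unions.

By Proposition 3(2), $G$ is 2-transitive on $X$. By (H1), $G_{\infty,0}=H$. The action is faithful, because no non-trivial element of $H$ fixes $y_1$. Lemma 1 gives a Moufang set with root groups isomorphic to $U$.

By (4), the normal closure $G^\dagger$ of $U$ contains $th$ for every $h\in H$. So it contains $H$, and $G^\dagger=G$ by Lemma 1. **Thus the Hua subgroup is exactly $H$.**

Let $M$ be a non-trivial normal subgroup of $G$. It is transitive, so every root group is an $M$-conjugate of $U$. Hence $G=MU$.

Suppose $M\cap U=1$. Then there is a retraction $G\to U$. It kills $t$, because $U$ has no involutions. Applying it to (4) with $h=1$ contradicts (5). So
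$$G=MU\quad\text{and}\quad M\cap U\neq1 .\tag{6}$$
In particular, $G$ has no regular normal subgroup.

**(a)** A free basis of $U_n$ extends to a free basis of $U_{n+1}$, so $U$ is free. It is non-abelian, since $U_1=U_0*\Phi$ with both factors non-trivial.

**(b)** The group $U$ is torsion-free, contains $V$, and has exactly two conjugacy classes. So it is simple, and (6) gives $M=G$.

**(c)** The group $U$ is an increasing union of groups in $\mathcal P$, so it is a locally finite $p$-group. It is perfect by (3). By (6), $G/M$ is a $p$-group. If $H$ is not a $p$-group, then $M$ contains a non-trivial element of $H$. Now (3) gives $U\le M$, so $M=G$.

This proves Theorem B. Corollary C is case (c) with $H=1$. ∎
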